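\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\ms}[1]{\mathscr #1}
\renewcommand{\H}{\operatorname{H}}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}

\title{The Hasse principle for classical groups over arithmetic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

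\begin{abstract}
We prove Colliot-Th\'el\`ene's conjectural Hasse principle for torsors under simply connected groups of classical type over the function field of a curve over a number field, when the curve has no real points. The group need not be constant, and no condition is imposed on the index or the ramification of its underlying division algebra.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the arithmetic of division algebras, with or without involution, over the function field of an arithmetic surface. Let $k$ be a number field, $C$ a smooth projective geometrically connected curve over $k$, and $F=k(C)$. For a place $v$ of $k$, write $F_v=k_v(C)$.

\begin{theorem}
Suppose that $C$ has no real points (for example, that $k$ is totally imaginary). If $G$ is a semisimple simply connected group of classical type over $F$, then the map
$$\H^1(F,G)\to\prod_v\H^1(F_v,G)$$
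is injective.
\end{theorem}

Classical type means that every simple factor has type $A$, $B$, $C$ or $D$, trialitarian $D_4$ being excluded. The theorem thus covers the groups $\SL_1(A)$, $\SU(A,\sigma)$, $\Sp(A,\sigma)$ and $\Spin(A,\sigma)$ attached to arbitrary algebras over a field such as $\Q(i)(t)$.

Colliot-Th\'el\`ene conjectured this statement, for all $C$ and all simply connected $G$, in a 1991 letter to Serre; see \cite{PP}. He observed that for $\SL_1(A)$ with $A$ of squarefree index it follows from theorems of Merkurjev--Suslin \cite{MS} and Kato \cite{Ka}. Gille treated groups defined over $k$ when $F=k(t)$. Parimala and Preeti \cite{PP} treated groups defined over $k$ of classical type (with squarefree index in type $A$) and of types $G_2$ and $F_4$. The analogous conjecture over $p$-adic curves \cite{CTPS} was proved for classical groups at good residue characteristics in \cite{Hu,Pr,PPS,PS2}. Over a number field the wild primes cannot be avoided. We do not treat curves with real points or exceptional groups.

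Our starting point was Lieblich's approach to division algebras over surfaces over finite fields \cite{Li1,Li2}. There one fixes the local structure along the ramification locus, finds a geometrically integral moduli space of twisted sheaves, and applies the Lang--Weil estimates. We also begin by fixing the structure near the points where the algebra is non-trivial. Since nothing like the Lang--Weil estimates is available, we then move the problem by transfer to finite covers of $C$. No bound on the index over $F$ is needed.

Several parts of the proof follow earlier work. The induction in Section \ref{S:sha} is modeled on that of Bayer-Fluckiger and Parimala \cite{BP1}. The use of unipotent subgroups for strong approximation goes back to Harder \cite{Ha1}. The reciprocity relation in Section \ref{S:rigid} is the one used by Rosset and Tate \cite{RT}, and Lemma \ref{L:residue} is a hermitian form of the residue theorem of \cite{GHKS}.

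There are three further ingredients. The first is a topology on $F$ which measures a function only at the $p$-adic points where a given algebra is non-split. A locally trivial torsor has approximate rational points in this topology. Moreover, a small perturbation of a polynomial defining a splitting field defines fields over which the algebra is split at every place. This suffices for inner type $A$ and type $C$.

The second is a rigidity statement: the transfer of the root of such a polynomial depends only on the constant term (Proposition \ref{P:rigid}). It lets us write a locally trivial unitary or orthogonal form as a sum of transfers, from splitting fields, of forms which \emph{each} have trivial discriminant.

The third is a computation of zero-cycles with coefficients on Severi--Brauer varieties in cohomological dimension $3$. It shows that such sums are detected by their invariants in degrees $2$ and $3$.

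\section{Notation}

A field $F=k(C)$ as in the theorem will be called \emph{admissible}. A finite extension $L$ of $F$ is admissible, and $L\otimes_FF_v$ is the product of its local function fields above $v$. The fields $F$ and $F_v$ have cohomological dimension at most $3$, and $F_v$ has dimension $1$ if $v$ is archimedean. ``Locally'' means ``over every $F_v$.'' We write $F_y$ for the completion of $F$ at a closed point $y\in C$, and $F_x$ for the completion of $F_v$ at a closed point $x\in C_v=C\otimes k_v$. Kato's theorem \cite[Theorem 0.8]{Ka} says that a locally trivial class in $\H^3(F,\Q/\Z(2))$ or $\H^3(F,\mu_n^{\otimes2})$ is trivial.

We put $\H^i(L)=\H^i(L,\Z/2)$, and we use the isomorphisms $e_i:I^i(L)/I^{i+1}(L)\to\H^i(L)$ of \cite{OVV,Vo}, which commute with transfers. In particular $I^4(F)=I^4(F_v)=0$.

An \emph{algebra} is an Azumaya algebra $A$ over a finite \'etale $F$-algebra, so that finite products of algebras are algebras. A field $L\supset F$ \emph{splits} $A$ if $A\otimes_FL$ has trivial Brauer class. A finite extension $L/F$ is \emph{good} (for $A$) if $A\otimes_FL$ is locally split. A monic polynomial in $F[Z]$ is \emph{good} if each of its irreducible factors defines a good field. For involutions and hermitian forms we follow \cite{KMRT}.

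\section{Preliminaries on approximation}

\subsection{Groups over Laurent series fields}

\begin{prop}\label{P:laurent}
Let $G$ be absolutely almost simple and simply connected over $E=\kappa((t))$.
\begin{enumerate}
\item If $\kappa$ is $p$-adic and $U^\pm$ are the unipotent radicals of opposite proper parabolic $E$-subgroups, then $U^\pm(E)$ generate $G(E)$.
\item If $\kappa$ is a number field, a $G$-torsor which is trivial over every $\kappa_w((t))$ is trivial.
\end{enumerate}
\end{prop}
\begin{proof}
We use Bruhat--Tits theory \cite{BrT}. Let $I$ be the set of simple affine roots over the maximal unramified extension of $E$. As $G$ is simply connected, the corresponding coroots generate the cocharacter lattice of a maximal split torus over that field. The relations among them are the multiples of a single relation with positive coefficients. Hence the reductive quotient $\mathsf M$ of a parahoric $E$-subgroup of type $J\subsetneq I$ has a resolution of Galois modules
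$$0\to\Z\to\Z[I\setminus J]\to\pi_1(\mathsf M)\to0.$$
The flasque torus attached to $\mathsf M$ is therefore stably quasi-trivial. By \cite[\S\S6, 8, 9]{CT}, $\mathsf M(\kappa)$ has a single $R$-equivalence class if $\kappa$ is $p$-adic, and $\mathsf M$-torsors satisfy the Hasse principle if $\kappa$ is a number field.

(1) By \cite[\S6]{BoT} and \cite[Th\'eor\`eme 7.2]{Gi}, $U^\pm(E)$ generate the group of $R$-trivial elements. Parahoric subgroups generate $G(E)$, so consider one of them, $\ms G(\kappa[[t]])$. A Levi subgroup $\mathsf M\subset\ms G_\kappa$ lifts compatibly modulo all powers of $t$, by linear reductivity. In a closed embedding $\ms G\subset\operatorname{GL}_n$, this formal lift is conjugate under $\operatorname{GL}_n(\kappa[[t]])$ to the constant representation, so it is algebraic. Thus each element of $\mathsf M(\kappa)$ has an $R$-trivial lift. An element of the pro-unipotent kernel of $\ms G(\kappa[[t]])\to\mathsf M(\kappa)$ lies in a divisible abelian subgroup. The Zariski closure of this subgroup is the product of a torus and a vector group, whose group of $R$-classes has finite exponent. So that element is $R$-trivial too.

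(2) By Steinberg's theorem the torsor is trivial over an unramified extension. Let $G'$ be the twisted group. Choose parahoric $E$-subgroups of $G$ and $G'$, of types $J$ and $J'$. Over each $\kappa_w((t))$ the group $G'$ has parahorics of both types, and its minimal parahorics are conjugate. So the reductive quotient $\mathsf M'$ has a parabolic subgroup of type $J\cap J'$ over each $\kappa_w$, and hence over $\kappa$ by Harder's Hasse principle for flag varieties \cite{Ha2}. It follows that $G'$ has an $E$-parahoric of type $J\cap J'$, and so one of type $J$. This gives a reduction of the torsor to the chosen parahoric $\ms G$ of $G$. The reduction is trivial over each $\kappa_w[[t]]$, because $G(\kappa_w((t)))$ is transitive on rational parahorics of type $J$. Since $\H^1(\kappa[[t]],\ms G)=\H^1(\kappa,\mathsf M)$, it is trivial.
\end{proof}

\subsection{The topology attached to an algebra}

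Fix an algebra $A$, and spread it out to an Azumaya algebra over a finite \'etale cover of a dense open $C^\circ\subset C$. A closed point of $C^\circ$ or $C_v^\circ$ is \emph{split} if the fiber of $A$ there is split. A \emph{bad point above $v$} is a point $x\in C^\circ(k')$, with $k'/k_v$ finite, at which the fiber is not split. The bad points form an open subset of each $C^\circ(k')$, and there are none above archimedean places.

There is a split closed point $\infty\in C^\circ$. Indeed, let $P\in F[Z]$ be a monic polynomial defining a splitting field. Outside a non-empty finite set $S\supset C\setminus C^\circ$ it defines an \'etale cover which splits $A$. If $c\in F$ has poles of high order at all points of $S$, then $P(c)$ has a zero outside $S$, and the cover has a point of degree one above it. Put $R=\Gamma(C\setminus\{\infty\},\ms O)$ and $R_v=R\otimes k_v$.

\begin{defn}
Let $B\subset F$ be the ring of functions which are regular and of absolute value at most $1$ at every bad point.
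\end{defn}

\begin{lem}\label{L:bounded}
\begin{enumerate}
\item If all poles of $f\in F_v$ are split, then $f$ is bounded on the bad points above $v$.
\item If $f\in F$ is regular (resp.\ vanishes) along $C\setminus C^\circ$, then for almost all $v$ we have $|f|\le1$ (resp.\ $|f|<1$) on the bad points above $v$.
\end{enumerate}
\end{lem}
\begin{proof}
The local rings of a rigid analytic curve are henselian, so $A$ is split on a rigid neighborhood of each pole of $f$. Outside these neighborhoods $f$ is bounded. For (2), spread everything out over a ring of $S$-integers. Rings of integers of local fields have trivial Brauer group, so for almost all $v$ each bad point specializes into the closure of $C\setminus C^\circ$.
\end{proof}

Thus every element of $R$ has a non-zero integer multiple in $B$, and there is a non-zero $\delta_0\in B$ with $|\delta_0|<1$ at every bad point. The ideals $\delta B$, for $0\ne\delta\in B\cap R$, form a basis of neighborhoods of $0$ for a ring topology on $F$. We call it the \emph{$A$-topology}, and we give finite-dimensional $F$-vector spaces the product topology. Polynomial maps are continuous, and non-empty open sets are Zariski dense.

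\begin{lem}\label{L:krasner}
Let $Q_0\in F[Z]$ be monic, and suppose that each of its irreducible factors defines a splitting field of $A$. Then every monic $Q$ of the same degree which is close enough to $Q_0$ is good.
\end{lem}
\begin{proof}
Let $P$ be the radical of $Q_0$, and choose $n$ with $Q_0\mid P^n$. After rescaling $Z$ we may assume that $P$, $Q_0$ and $P^n/Q_0$ lie in $B[Z]$. The discriminant $\Delta$ of $P$ lies in the ideal $(P,P')$ of $B[Z]$. Suppose $Q\equiv Q_0$ modulo $(\delta_0\Delta^2)^nB[Z]$.

Let $x\in C^\circ(k')$ be bad with $\Delta(x)\neq0$, and let $z$ be a root of the specialization $Q_x$. Then $|z|\le1$ and $|P_x(z)|<|\Delta(x)|^2$, so $|P'_x(z)|\ge|\Delta(x)|$. By Hensel's lemma $P_x$ has a root in $k'(z)$. Unless $x$ lies over a fixed finite subset of $C$, it follows that $k'(z)$ splits the fiber of $A$.

So if $L$ is defined by a factor of $Q$ and $v$ is finite, each component of $A\otimes L\otimes F_v$ gives a Brauer class on an open $p$-adic curve which vanishes at all closed points. Such a class is unramified. Indeed, near a point with residue $\chi\neq0$ and parameter $\pi$, its value at $x$ is a constant plus $(\chi,\pi(x))$, which is non-constant by local class field theory. The class then vanishes by Lichtenbaum's duality \cite{Lic}.
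\end{proof}

\subsection{Approximate solutions}

Let $V=F^s$. Given $0\ne t\in R$ and points $p_y\in F_y^s$, we say that $p_v\in R_v[1/t]^s$ \emph{matches the $p_y$ to order $n$} if $p_v\equiv p_y$ modulo $t^n$ at each point of $C_v$ above a zero $y$ of $t$.

\begin{lem}\label{L:runge}
Let $\varphi=(\varphi_i)$ be a finite family of polynomials on $V$, and let $\psi$ be another polynomial. For each closed point $y\neq\infty$, let $p_y\in F_y^s$ satisfy $\varphi(p_y)=0\ne\psi(p_y)$. Suppose that for all sufficiently divisible $t$, all $n$ and all finite $v$, there is $p_v\in R_v[1/t]^s$ matching the $p_y$ to order $n$, such that $\varphi(p_v)=0$ and all zeros of $\psi(p_v)$ on $\spec R_v[1/t]$ are split. Then there are $p\in V$ with $\psi(p)\ne0$ and $\varphi(p)/\psi(p)$ arbitrarily close to $0$.
\end{lem}
\begin{proof}
Fix $0\ne\delta\in B\cap R$. Choose $t$ so that its zero set $T$ is non-empty and contains $C\setminus C^\circ$, and so that $R[1/t]$ contains $\delta^{-1}$ and the coefficients of $\varphi$ and $\psi$. Choose $p_0\in R[1/t]^s$ congruent to $p_y$ modulo $t^n$ for all $y\in T$. Taylor expansion at the $p_y$ gives
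$$\varphi(p_0+t^nu)=t^N\Phi(u),\qquad\psi(p_0+t^nu)=\psi(p_0)+t^N\Psi(u),$$
where $\Phi$ and $\Psi$ have coefficients in $R$ and $N\to\infty$ with $n$. Fix $n$ so large that $t^N/(\delta\psi(p_0))$ vanishes on $T$.

By Lemma \ref{L:bounded}, there is a finite set $\Sigma$ of finite places with the following property. At bad points above $v\notin\Sigma$, the coefficients of $\Phi$ and $\Psi$ have absolute value at most $1$, and $|t^N/(\delta\psi(p_0))|<1$. For $v\in\Sigma$, write $p_v=p_0+t^nu_v$ with $u_v\in R_v^s$. Then $\Phi(u_v)=0$. The function $t^N/(\delta\psi(p_v))$ has only split poles, so it is bounded on the bad points above $v$.

The coordinates of the $u_v$ are $k_v$-linear combinations of finitely many elements of $R\cap B$. Approximate the coefficients by $\Sigma$-integers of $k$, which are dense in $\prod_{v\in\Sigma}k_v$. This gives $u\in R^s$; put $p=p_0+t^nu$. Looking at $T$ shows that $\psi(p)\ne0$. For $v\notin\Sigma$ we have $|\varphi(p)/\psi(p)|\le|\delta|$ at the bad points, by the choice of $\Sigma$. For $v\in\Sigma$ the same holds once the approximation is good enough, since $\Phi(u)\to0$ and $\Psi(u)\to\Psi(u_v)$ uniformly on the bad points. (The finitely many zeros of denominators may be ignored, because the set of bad points is open.) Thus $\varphi_i(p)/\psi(p)\in\delta B$.
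\end{proof}

\begin{prop}\label{P:approx}
Let $X$ be one of the following $F$-varieties:
\begin{enumerate}
\item[(a)] a locally trivial torsor under an isotropic, absolutely almost simple, simply connected group $G$;
\item[(b)] the variety of idempotents of reduced rank $1$ in a locally split algebra $A'=\operatorname M_2(A'')$.
\end{enumerate}
Let $j:X\to V$ be a morphism.
\begin{enumerate}
\item Each $X(F_y)$ is non-empty. Given points $\xi_y\in X(F_y)$, a sufficiently divisible $t$, an integer $n$ and a finite place $v$, there is $\xi_v\in X(F_v)$ such that $j(\xi_v)$ lies in $R_v[1/t]^s$ and matches the $j(\xi_y)$ to order $n$.
\item If a polynomial map $\varphi$ on $V$ vanishes on $j(X)$, then it takes values arbitrarily close to $0$ in the $A$-topology, for any algebra $A$.
\end{enumerate}
\end{prop}
\begin{proof}
In case (b), let $G$ be the Weil restriction to $F$ of $\SL_1(A')$. In both cases $G(F_x)$ is transitive on $X(F_x)$. In case (a), $X(F_y)\neq\emptyset$ by Proposition \ref{P:laurent}(2). In case (b), $A'$ splits over $F_y$, since characters and Brauer classes of number fields satisfy the Hasse principle.

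Spread out $G$, $X$ and $j$ over $R[1/t]$. Then $X$ has an $\widehat{\ms O}_x$-point for each closed point $x$ of $\spec R_v[1/t]$, because a generically trivial torsor under a reductive group over a complete discrete valuation ring is trivial \cite{Ni}.

The unipotent radicals $U^\pm$ of opposite minimal parabolic $F$-subgroups are affine spaces, so they satisfy strong approximation over $R_v$. By Proposition \ref{P:laurent}(1), the closure of $G(F_v)$ in the restricted product of the $G(F_x)$, for $x\in\spec R_v$, contains every factor. It is therefore the whole product. Translating a point of $X(F_v)$ by a suitable element of $G(F_v)$ proves (1). Part (2) follows from Lemma \ref{L:runge} with $\psi=1$.
\end{proof}

\section{Norms from splitting fields}

\subsection{Reduced norms}\label{S:norms}

We use the following induction twice. Let $E$ be a field of characteristic $0$ containing $\mu_\ell$. Let $A$ be a non-split algebra of $\ell$-power period whose center $K$ is either $E$ or, if $\ell=2$, a quadratic \'etale $E$-algebra. By \cite{MS}, $(\operatorname{per}(A)/\ell)[A]$ is a sum of symbols $\beta_1+\dots+\beta_s$ over $K$. Take $s$ minimal. If $K\ne E$, let $s'$ be the least symbol length of $\cores\beta_1$ among such presentations, and otherwise let $s'=0$. The \emph{complexity} of $A$ is $(\operatorname{per}(A),s,s')$, ordered lexicographically. It does not increase under extension of $E$.

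There is a symbol $\beta$ of degree $\ell$ over $E$ such that the complexity drops over every field which splits $\beta$. If $s'>0$, take a symbol in a shortest expression for $\cores\beta_1$. If $s'=0$, then $\beta_1$ is the restriction of a symbol $\beta$ over $E$, by Albert's theorem when $K\neq E$ \cite[2.22, 3.1]{KMRT}.

Let $N(A)\subset F^*$ be the subgroup generated by the norms from finite splitting fields. If $A$ has center $F$, then $N(A)=\Nrd(A^*)$.

\begin{thm}\label{T:norm}
Let $F$ be admissible.
\begin{enumerate}
\item If $A$ has center $F$ and $\lambda\in F^*$ is locally a reduced norm from $A$, then $\lambda\in\Nrd(A^*)$.
\item If $A$ is locally split, has $2$-power period, and has quadratic \'etale center $K$, then $N(A)=F^*$.
\end{enumerate}
\end{thm}
\begin{proof}
The group $F^*/N(A)$ is torsion. By restriction and corestriction we may assume in (1) that $A$ has $\ell$-power period and that $\mu_\ell\subset F$. We induct on the complexity, over all admissible fields. Replace $A$ by $\operatorname M_2(A)$, let $\beta$ be as above, and use the topology attached to $A\times\beta$. Choose a monic irreducible $P$ defining a splitting field of $A\times\beta$, and let $c\in N(A)$ be the norm of its root.

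We claim that $\lambda N(A)$ contains elements arbitrarily close to $c$, where in case (2) $\lambda\in F^*$ is arbitrary. In case (1), apply Proposition \ref{P:approx} to the torsor $\{\Nrd=c/\lambda\}\subset A$.

In case (2), the same proposition gives $g\in A$ whose reduced characteristic polynomial is close to $Z^{n-1}(Z-1)$, where $n=\deg A$. We may take $g$ in any dense Zariski open set, so that $K[g]$ is a maximal \'etale subalgebra. The tensor product over $K$ of $K[g]$ and its conjugate descends to an \'etale $F$-algebra $E$, whose factors split $A$. The element $\epsilon=g\otimes\bar g\in E$ has characteristic polynomial close to $Z^{n^2-1}(Z-1)$. So the norm of $1+(c/\lambda-1)\epsilon$ is close to $c/\lambda$, and it is non-zero for general $g$. This proves the claim.

We may therefore assume that $\lambda$ is close to $c$. Multiply the constant term of $P$ by $\lambda/c$. By Lemma \ref{L:krasner}, we see that $\lambda$ is a product of norms $N_{L/F}(z)$, where the fields $L$ are good for $A\times\beta$. By Kato's theorem $(z)\cup\beta=0$ over $L$. Hence, by \cite[Theorem 12.2]{MS}, $z$ is a norm from a field $L'/L$ which splits $\beta$. Over $L'$ the algebra $A$ is locally split and has smaller complexity, so $N(A_{L'})=L'^*$.
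\end{proof}

\subsection{Rigidity of transfers}\label{S:rigid}

Fix an algebra $A$ and an abelian group $\ms M$. Suppose given homomorphisms $[L,\cdot\,]:L^*\to\ms M$ for all good fields $L$, such that
$$[L',z]=[L,N_{L'/L}(z)]$$
for every $F$-embedding $L\to L'$. If $Q=\prod Q_i^{n_i}$ is the factorization of a good polynomial and $u\in F[Z]$ is prime to $Q$, put $[Q,u]=\sum n_i[F[Z]/Q_i,u]$. Fix a good field $L_0$, and let $m$ be the product of $[L_0:F]$ and the number of roots of unity in $F$. Note that $m$ is even.

\begin{prop}\label{P:rigid}
Let $Q_0$ be as in Lemma \ref{L:krasner}, of degree $rm$ with $r\ge2$. If $Q$ and $Q'$ are monic of degree $rm$ and close enough to $Q_0$, and $Q(0)=Q'(0)\ne0$, then $[Q,Z]=[Q',Z]$.
\end{prop}
\begin{proof}
If $F$ is good, both sides equal $[F,Q(0)]$. So we assume that $F$ is not good. Good polynomials then have no linear factors.

Computing in $L\otimes L_0$ gives $[L_0:F]\cdot[L,z]=[L_0,N_{L/F}z]$. Consequently,
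\begin{equation}\label{E:torsion}
m\sum[L_i,z_i]=0\quad\text{whenever }\prod N_{L_i/F}(z_i)\text{ is a root of unity.}
\end{equation}
Next let $Q_1,Q_2$ be coprime good polynomials of even degree. Taking the two norms of $Z_1-Z_2$ on the tensor products of their residue fields gives $[Q_1,Q_2]=[Q_2,Q_1]$. With $T=Q_2-Q_1$, this reads
\begin{equation}\label{E:recip}
[Q_1,T]=[Q_2,-T].
\end{equation}

Choose $0\neq\delta\in B$ so that the set $\ms U$ of monic polynomials of degree $rm$ congruent to $Q_0$ modulo $\delta B[Z]$ consists of good polynomials. Applying \eqref{E:recip} with $T=\delta^m$, and then \eqref{E:torsion}, shows that $[Q_2,-1]=0$ for all $Q_2\in\ms U$. So the sign in \eqref{E:recip} can be dropped on $\ms U$.

Now suppose that $Q_1,Q_2\in\ms U$ differ by $T=Z^ju^m$, where
$$j\in\{1,m-1\},\qquad u=x(Z-a)^{r-1},\qquad a\in\Z,\qquad0\ne x\in\delta B.$$
They are coprime, because $T$ has only linear factors. We obtain
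$$j\bigl([Q_1,Z]-[Q_2,Z]\bigr)+m\bigl([Q_1,u]-[Q_2,u]\bigr)=0.$$
The two norms of $Z$ agree, as $Q_1(0)=Q_2(0)$. The two norms of $T$ both equal the resultant of $Q_1$ and $Q_2$. So the two norms of $u$ differ by a root of unity. By \eqref{E:torsion}, $m$ kills both differences. Since $j$ is prime to $m$, we get $[Q_1,Z]=[Q_2,Z]$.

It remains to join $Q$ to $Q'$ by such moves. The polynomials $Z^j(Z-a)^{(r-1)m}$ span, over $\Q$, the polynomials of degree less than $rm$ with no constant term. Choose a basis among them. If $Q$ and $Q'$ are close enough to $Q_0$, the coordinates of $Q'-Q$ in this basis have the form $m!\,\delta^{m-1}x$ with $x\in\delta B$. Finally,
$$m!\,\delta^{m-1}x=\sum_{i=0}^{m-1}(-1)^{m-1-i}\binom{m-1}{i}\bigl((x+i\delta)^m-(i\delta)^m\bigr)$$
is an integral combination of $m$th powers of elements of $\delta B$. All the intermediate polynomials lie in $\ms U$.
\end{proof}

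\subsection{Zero-cycles on Severi--Brauer varieties}

Let $A$ have $2$-power period and center $K$ of degree at most $2$ over the base field. Let $Y$ be the Weil restriction of its Severi--Brauer variety. For a variety $W$ over a field $E$ of characteristic $0$ with $\operatorname{cd}_2E\le n$, consider Kato's complex
$$C_a(W)=\bigoplus_{w\in W,\ \dim w=a}\H^{a+n}(E(w)).$$

\begin{lem}\label{L:kato}
The corestriction $C_\bullet(Y)\to\H^n(E)$ is a quasi-isomorphism.
\end{lem}
\begin{proof}
First let $X$ be a conic. The Hochschild--Serre sequence gives $\H^{n+1}(X)=\H^{n-1}(E)$ and $\H^{n+2}(X)=\H^n(E)$. So the localization sequence reads
$$\bigoplus_x\H^{n-1}(E(x))\to\H^{n-1}(E)\to C_1(X)\to C_0(X)\to\H^n(E)\to0.$$
By \cite[Theorem 2.1]{OVV}, the cokernel of the first map embeds in $\H^{n+1}(E)=0$. So the assertion holds for $X$.

We now induct on the complexity, over all pairs $(E,n)$. If $A$ is split, $Y$ is stratified by one rational point and by affine spaces of positive dimension over finite extensions of $E$. The complexes of the latter are acyclic by homotopy invariance \cite{Ro}, since cohomology vanishes above degree $n$. In general, let $X$ be the conic of the symbol $\beta$ of Section \ref{S:norms}, and consider
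$$C_\bullet(Y)\leftarrow C_\bullet(Y\times X)\to C_\bullet(X).$$
Filter each map by the dimension of the image point. The graded pieces are the corestriction maps of the fibers, with $n$ increased by that dimension. On the left the fibers are conics, and on the right they have smaller complexity. So both maps are quasi-isomorphisms.
\end{proof}

\begin{prop}\label{P:cycles}
Let $F$ be admissible and let $D=\dim Y$.
\begin{enumerate}
\item For $j=2,3$, corestriction identifies $\H^j(F)$ with the cokernel of the residue map
$$\bigoplus_{\text{curves }\Gamma\subset Y}\H^{j+1}(F(\Gamma))\to\bigoplus_{\text{closed }y\in Y}\H^j(F(y)).$$
\item Every class in $\H^1(F)$ is the trace of a class in $\H^{2D+1}(Y)$ which is supported on a curve.
\end{enumerate}
\end{prop}
\begin{proof}
Geometrically $Y$ is a product of projective spaces, and $\operatorname{cd}F\le3$. So the trace $\H^{2D+j}(Y)\to\H^j(F)$ is bijective for $j\ge2$ and surjective for $j=1$. The niveau spectral sequence has terms $E^1_{a,j}=\bigoplus_{\dim y=a}\H^{a+j}(F(y))$, which contribute to $\H^{2D+j-a}(Y)$. Its differentials are $d^r:E^r_{a,j}\to E^r_{a-r,j-r+1}$. The terms with $j>3$ vanish, and $E^2_{a,3}=0$ for $a>0$ by Lemma \ref{L:kato}. Hence $E^2_{0,j}=\H^{2D+j}(Y)$ for $j=2,3$, and only terms with $a\le1$ contribute to $\H^{2D+1}(Y)$.
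\end{proof}

\section{Hermitian forms}

In this section $F$ is admissible and $(A,\sigma)$ is an algebra of $2$-power period with involution. Either $\sigma$ is orthogonal and the center is $K=F$, or $\sigma$ is unitary and the center is $K=F[\sqrt d\,]$. In the unitary case $K$ may be split, and then all forms are hyperbolic. We write $\alpha$ for the Brauer class of $A$.

A \emph{form} is a non-degenerate hermitian form over $(A,\sigma)$, and its \emph{rank} is the reduced dimension of its module. We write $h^g=h(g\,\cdot,g\,\cdot)$, and $\Tr_{L/F}$ for the transfer defined by the trace of $L/F$. If $A$ is split, we identify forms, up to a common scalar, with quadratic forms. In the unitary case these are the multiples of $\langle1,-d\rangle$.

\subsection{Pairs and their invariants}

A \emph{pair} $\gamma=(h,h')$ consists of two forms on the same module $M$. Write $h'=h(\cdot,a\,\cdot)$ and put
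$$\det\gamma=\Nrd(a)\in F^*,\qquad w(\gamma)=[h']-[h]\in W(A,\sigma).$$
If $w(\gamma)=0$, then $\det\gamma=z\bar z$ for some $z\in K^*$.

When $\det\gamma=1$, the variety $\{g\in\SL(M):h'^g=h\}$ is a torsor under $\SO(h)$ or $\SU(h)$. In the orthogonal case, let $\inv\gamma\in\H^2(F)$ be the obstruction to lifting it to $\Spin(h)$. In the unitary case, let $\inv\gamma$ be its Rost invariant. This lies in $(d)\cup\H^2(F)$, since the torsor is trivial over $K$. If $A$ is split, $\inv\gamma$ equals $e_2(w(\gamma))$ and $e_3(w(\gamma))$ respectively \cite[\S31]{KMRT}.

These invariants are additive for orthogonal sums and commute with transfers. For $\inv$, this is because block diagonal embeddings lift to the spin groups and have Rost multiplier $1$, and because the Rost invariant of a Weil restriction is given by corestriction \cite{Me2}.

Let $\ms P(F)$ be the Grothendieck group of the monoid of isomorphism classes of pairs. Then $\det$ and $w$ extend to $\ms P(F)$. An element of $\ker\det$ is a difference of two pairs of determinant $1$: if $\det\gamma_1=\det\gamma_2$, add the reverse of $\gamma_2$ to both. By additivity, $\inv$ extends to a homomorphism on $\ker\det$.

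\begin{defn}
Let $\ms J(F)\subset\ms P(F)$ be the subgroup generated by the transfers of pairs of determinant $1$ from finite splitting fields. Put
$$\ms K(F)=\ms J(F)+\{\gamma:\det\gamma=1,\ w(\gamma)=0,\ \inv\gamma=0\}.$$
\end{defn}

Both subgroups are preserved by transfers. By Proposition \ref{P:cycles}(1), $\inv$ maps $\ms J(F)$ onto $\H^2(F)$ in the orthogonal case and onto $(d)\cup\H^2(F)$ in the unitary case.

We recall two facts about the orthogonal case \cite[\S2]{BP1}, \cite[\S3]{BP2}. For torsors under the special orthogonal groups of hyperbolic forms, the obstruction in $\H^2(F)$ is determined modulo $\{0,\alpha\}$ by the Witt class of the associated form. For torsors under their spin groups, the Rost invariant is determined modulo $\H^1(F)\cup\alpha$ by that Witt class.

\subsection{Transfers from splitting fields}

\begin{lem}\label{L:residue}
Let $\Gamma$ be a smooth projective curve over $F$, and let $h$ be a form over $F(\Gamma)$ with values in the differentials. Then $\sum_x\Tr_{F(x)/F}\partial_xh=0$ in $W(A,\sigma)$.
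\end{lem}
\begin{proof}
Choose an $A\otimes\ms O_\Gamma$-lattice $\Lambda$ contained in its dual $\Lambda^\#$. The sum is the class of the residue form on $\H^0(\Gamma,\Lambda^\#/\Lambda)$. By Serre duality, the image of $\H^0(\Gamma,\Lambda^\#)$ is its own orthogonal complement.
\end{proof}

\begin{prop}\label{P:top}
Let $\eta\in\ms J(F)$ satisfy $\inv\eta=0$. In the orthogonal case, assume also that $w(\eta)$ is the Witt class of a torsor with trivial Rost invariant under the spin group of a hyperbolic form. Then $w(\eta)=0$.
\end{prop}
\begin{proof}
Over a splitting field $L$ there is a form $h_L$ of rank $1$, unique up to a scalar. We claim that the rule
$$\iota_j\bigl(\cores_{L/F}e_j(q)\bigr)=\Tr_{L/F}(q\,h_L),\qquad q\in I^j(L),$$
defines homomorphisms $\iota_3:\H^3(F)\to W(A,\sigma)$ and $\iota_2:\H^2(F)\to W(A,\sigma)/\operatorname{im}\iota_3$. Take $j=3$ first and then $j=2$. The right side depends only on $e_j(q)$, and not on the choice of $h_L$. By the projection formula, it suffices to consider the residue fields of closed points of $Y$. Let $\Gamma$ be the normalization of a curve in $Y$, and let $q\in I^{j+1}(F(\Gamma))$. Then $\partial_x(q\,h_{F(\Gamma)})\equiv(\partial_xq)h_{F(x)}$ modulo $I^{j+1}(F(x))h_{F(x)}$. So the claim follows from Lemma \ref{L:residue} and Proposition \ref{P:cycles}(1).

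We have $w(\eta)\equiv\iota_2(\xi)$ for a class $\xi\in\H^2(F)$, where $\inv\eta=\xi$ in the orthogonal case and $\inv\eta=(d)\cup\xi$ in the unitary case.

In the unitary case $\iota_3=0$, since $I^4=0$. Also $(d)\cup\xi=0$ means that $\xi$ is a corestriction from $K$. By Proposition \ref{P:cycles}(1) over $K$, it is a sum of corestrictions from splitting fields containing $\sqrt d$. Over these all forms are hyperbolic, so $w(\eta)=0$.

In the orthogonal case $w(\eta)=\iota_3(\rho)$ for some $\rho$. This is the Witt class of a spin torsor with Rost invariant $\rho$, obtained by transfer. Hence $\rho=f\cup\alpha$ for some $f\in\H^1(F)$. It remains to prove that $\iota_3(f\cup\alpha)=0$, and we may assume $\alpha\ne0$.

The tautological $A$-module of rank $1$ on $Y$ carries a form with values in an invertible sheaf $\ms L$, which is geometrically $\ms O(\pm2)$. The class $c_1(\ms L)\in\H^2(Y)$ is geometrically trivial, so it comes from $\H^2(F)$. It dies in the Brauer group of $Y$, and it is non-zero because $\ms L$ is not a square. By Amitsur's theorem, $c_1(\ms L)=\alpha$.

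By Proposition \ref{P:cycles}(2), $f$ is the trace of a class $\zeta$ supported on a reduced curve $W\subset Y$. On the components $\Gamma$ of $W$ it gives classes $e_3(q_\Gamma)$, with $q_\Gamma\in I^3(F(\Gamma))$, whose residues sum to zero at each point of $Y$. Scale each $q_\Gamma$ by a non-zero differential. For a closed point $y$, put
$$r_y=\sum_x\Tr_{F(x)/F(y)}\partial_xq_\Gamma\in I^3(F(y)),$$
the sum running over the points above $y$ of the normalization of $W$. Lemma \ref{L:residue} for quadratic forms gives $\sum_y\cores e_3(r_y)=0$.

Choose a rational section $s$ of $\ms L$ which is a generator at the singular points and the generic points of $W$. Dividing the tautological form by $s$ gives a form $h_s$ of rank $1$. At a point $y$ outside the divisor of $s$, the residues of the forms $q_\Gamma h_s$ add up to $r_yh_s(y)$. A point $y\in W$ on the divisor of $s$ is smooth on $W$, so $\zeta$ has a value $\zeta(y)\in\H^3(F(y))$. There the residue is $r'_yh_{F(y)}$, with $r'_y\in I^3(F(y))$ and
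$$e_3(r_y')=e_3(r_y)+\operatorname{ord}_y(s|_W)\,\zeta(y).$$
Indeed, the two residue forms of $q_\Gamma$ at $y$ lie in $I^3$, their invariants add up to $\zeta(y)$, and multiplication by a uniformizer exchanges them. Lemma \ref{L:residue} now shows that $\iota_3$ kills
$$\sum_y\operatorname{ord}_y(s|_W)\cores\zeta(y)=\operatorname{tr}\bigl(\zeta\cup c_1(\ms L)\bigr)=f\cup\alpha.\qedhere$$
\end{proof}

\subsection{Locally split algebras}\label{S:sha}

We first record two facts about biquadratic extensions.

\begin{lem}\label{L:biquad}
Let $K=F(\sqrt d)$ and $K'=F(\sqrt{d'})$ be distinct quadratic extensions.
\begin{enumerate}
\item If $b\in K'^*$ and $N_{K'/F}(b)$ is a norm from $K$, then $b\in F^*\cdot N_{KK'/K'}((KK')^*)$.
\item If $\rho\in(d)\cup\H^2(K')$ has trivial corestriction, then it is the restriction of a class in $(d)\cup\H^2(F)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Write $N_{K'/F}b=N_{K/F}z$, choosing $z$ so that $f=\operatorname{tr}b+\operatorname{tr}z\ne0$. Then $N_{KK'/K'}(b+z)=bf$.

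(2) Write $\rho=e_3(q)$, where $q$ is a $KK'/K'$-hermitian form of even rank and trivial discriminant. Its transfer to $F$ is hyperbolic, as $I^4(F)=0$. An anisotropic form with isotropic transfer represents an element of $\sqrt{d'}F^*$. By induction on the rank, $q$ is Witt equivalent to $\sqrt{d'}\,(q_0)_{K'}$ for a $K/F$-hermitian form $q_0$ of even rank. Let $f$ be the discriminant of $q_0$. Then $\langle1,-f\rangle$ becomes hyperbolic over $K'$, and $\rho$ is the restriction of $e_3(q_0-\langle1,-f\rangle)$.
\end{proof}

\begin{prop}\label{P:sha}
Suppose that $A$ is locally split. If $\gamma\in\ms P(F)$ has $\det\gamma=1$ and $\inv\gamma=0$, and $w(\gamma)$ is locally zero, then $w(\gamma)=0$.
\end{prop}
\begin{proof}
In the unitary case the last two hypotheses are equivalent, by Kato's theorem and the vanishing of $I^4(F_v)$. We treat the unitary case first and then the orthogonal case, each by induction on the index. If $A$ is split, then $w(\gamma)$ lies in $I^3(F)$, and it vanishes by Kato's theorem. If the center is split there is nothing to prove.

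Witt groups inject under extensions of odd degree \cite{BL}. Apply Sylow theory to a maximal subfield of symmetric elements in the division algebra underlying $A$. After an extension of odd degree, this gives a quadratic extension $L=F(\sqrt c)$ such that $K\otimes L$ embeds in that division algebra. By induction, $w(\gamma)_L=0$.

Let $h$ be the anisotropic form representing $w(\gamma)$. Its module $M$ has even length. A Lagrangian of $h_L$ has the form $\{\sqrt c\,x+rx:x\in M\}$, where $r$ is a skew-adjoint endomorphism of $M$ with $r^2=c$.

\emph{The unitary case.} The self-adjoint endomorphism $\sqrt d\,r$ gives an action of $K'=F(\sqrt{cd})$, so $h=\Tr_{K'/F}h_1$. The index of $A$ is halved over $K'$. Hence $M$ has the same even length over $A\otimes K'$, and it carries a hyperbolic form $H_1$ there. Put $\gamma_1=(H_1,h_1)$, so that $\Tr w(\gamma_1)=w(\gamma)$.

We may modify $\gamma_1$ in two ways without changing $\Tr w(\gamma_1)$. We may add a pair of isometric forms, and we may add $\sqrt{cd}\,(\gamma_0)_{K'}$ for any $\gamma_0\in\ms P(F)$. Since $\Tr\gamma_1$ and $\gamma$ have the same Witt class, $N_{K'/F}(\det\gamma_1)$ is a norm from $K$. By Theorem \ref{T:norm}, the reduced norm of $A\otimes K'$ is surjective, and so is $\det:\ms P(F)\to F^*$, whose image contains $N(A)$. So Lemma \ref{L:biquad}(1) lets us arrange $\det\gamma_1=1$.

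Now $\cores\inv\gamma_1$ is locally equal to $e_3(w(\gamma))=0$, so it vanishes. By Lemma \ref{L:biquad}(2), a further modification with $\gamma_0\in\ms J(F)$ gives $\inv\gamma_1=0$. By induction $w(\gamma_1)=0$, and so $w(\gamma)=0$.

\emph{The orthogonal case.} Let $L$ act through $r$. Then $h$ is the trace of a form $h_1$ over $A\otimes L$, with the unitary involution extending $\sigma$. Define $\gamma_1=(H_1,h_1)$ as before, and let $b=\det\gamma_1$. The spin cover of $\SO(\Tr H_1)$ restricts on $\operatorname U(H_1)$ to the cover obtained by taking a square root of the reduced norm. So the special orthogonal torsor induced by $h_1$ has obstruction $(c)\cup(b)$. As $\inv\gamma=0$, this class is $0$ or $\alpha$.

Suppose that it equals $\alpha\ne0$. By Morita equivalence we may take $A$ to be a quaternion algebra. Let $h_2$ be the form on $A\otimes L$ obtained by extending a skew-hermitian form on $A$ and multiplying it by $\sqrt c$. Its trace is hyperbolic, and its discriminant algebra is $A$ \cite[\S10]{KMRT}. After adding $h_2$ to $h_1$, we may therefore assume that $(c)\cup(b)=0$.

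Then $b$ is a norm from $L$. By Theorem \ref{T:norm}, we can replace $h_1$ by an isometric form so that $\det\gamma_1=1$. Locally $A$ is split, and a hermitian form over a quadratic \'etale algebra is hyperbolic if its trace form is. So $w(\gamma_1)$ is locally zero, and it vanishes by the unitary case.
\end{proof}

\begin{cor}\label{C:sha}
If $L$ is good, then $\det:\ms P(L)/\ms K(L)\to L^*$ is an isomorphism.
\end{cor}
\begin{proof}
It is surjective by Theorem \ref{T:norm}. Let $\det\gamma=1$. After subtracting an element of $\ms J(L)$, we may assume that $\inv\gamma=0$. In the unitary case, Proposition \ref{P:sha} gives $w(\gamma)=0$.

In the orthogonal case, write $\gamma$ as a difference of pairs of determinant $1$. Adding the second pair to both, we may assume that both have trivial $\inv$. Lift them to spin torsors, and let $\rho$ be the difference of the Rost invariants. Locally $\rho=e_3(w(\gamma))$, so $2\rho=0$ by Kato's theorem. By Proposition \ref{P:cycles}(1), $\rho$ is a sum of corestrictions of classes $e_3(q)$, with $q$ in $I^3$ of a splitting field. Subtract from $\gamma$ the transfers of pairs of determinant $1$ representing these $q$. This keeps $\inv\gamma=0$ and makes $w(\gamma)$ locally zero, so Proposition \ref{P:sha} applies again.
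\end{proof}

\section{The Hasse principle}

Let $F$ be admissible, and let $(A,\sigma)$ be a simple algebra with involution, with center $K$ and $K^\sigma=F$. We use the $A$-topology throughout.

Let $h_0$ be the hyperbolic form on a module $M=M_1\oplus M_1^*$ of large rank. Choose an invertible regular semisimple endomorphism $\theta$ of $M_1$, with reduced characteristic polynomial $P\in K[Z]$, and put $g_0=\operatorname{diag}(\theta,1)$. Then $h_0^{g_0}=h_0(\cdot,a_0\,\cdot)$, where $a_0=\operatorname{diag}(\theta,\theta^*)$ has reduced characteristic polynomial
$$Q_0=P\bar P\in F[Z].$$
The conjugate of $A$ is isomorphic to $A^{\mathrm{op}}$, so each irreducible factor of $Q_0$ defines a splitting field. Thus Lemma \ref{L:krasner} applies to $Q_0$, and also to $P$ when $K=F$.

\subsection{Symplectic groups}

\begin{prop}\label{P:sp}
If $\sigma$ is symplectic, then locally isometric hermitian forms over $(A,\sigma)$ are isometric.
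\end{prop}
\begin{proof}
By Witt cancellation, it suffices to treat a form $h$ on $M$ which is locally isometric to $h_0$. Apply Proposition \ref{P:approx} to the $\Sp(h_0)$-torsor $\{p:h^p=h_0\}$ and the map $j(p)=pg_0\in\operatorname{End}(M)$. We obtain $g$ such that $h^g=h_0(\cdot,a\,\cdot)$, where the Pfaffian characteristic polynomial of $a$ is close to $P$. For general $g$ this polynomial is separable and $a$ is invertible. So $E=F[a]$ is a product of good fields.

The centralizer of $E$ in $\operatorname{End}(M)$ is a quaternion algebra over $E$, Brauer equivalent to $A_E$. The adjoint involution induces its canonical involution. By Theorem \ref{T:norm}, $a=b^*b$ for some $b$ in this algebra. Thus $h^g=h_0^b$.
\end{proof}

\subsection{Stable triviality for unitary and spin groups}

\begin{thm}\label{T:stable}
Let $\sigma$ be unitary or orthogonal, and let $\ms T$ be a locally trivial torsor under $\SU(h_0)$ or $\Spin(h_0)$. Then the form $h$ associated to $\ms T$ is hyperbolic.
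\end{thm}
\begin{proof}
By \cite{BL} we may make an extension of odd degree, and so assume that $A$ has $2$-power period. Put $\ms M=\ms P(F)/\ms K(F)$. For a good field $L$, define $[L,\cdot\,]$ as the composite
$$L^*\cong\ms P(L)/\ms K(L)\xrightarrow{\ \Tr\ }\ms M,$$
using Corollary \ref{C:sha}. We are then in the situation of Section \ref{S:rigid}. By adding hyperbolic forms before choosing $\theta$, we may assume that the rank of $M_1$ is divisible by the integer $m$ of that section.

The $\SL(M)$-torsor induced by $\ms T$ is trivial, by Theorem \ref{T:norm} over $K$. So we may take $h$ to be a form on $M$ such that $(h_0,h)$ has determinant $1$ and defines the $\SU(h_0)$- or $\SO(h_0)$-torsor given by $\ms T$. The Rost invariant of $\ms T$ vanishes by Kato's theorem. In both cases $\inv(h_0,h)=0$.

Map $\ms T$ to $\{p\in\SL(M):h^p=h_0\}$, and then to $\operatorname{End}(M)$ by $p\mapsto pg_0$. Proposition \ref{P:approx} gives an invertible $g$ with two properties:
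\begin{enumerate}
\item $\nu=\Nrd g$ is close to $\Nrd\theta=P(0)$;
\item $h^g=h_0(\cdot,a\,\cdot)$, where the reduced characteristic polynomial $Q$ of $a$ is separable and close to $Q_0$.
\end{enumerate}
The \'etale algebra $E=F[a]$ consists of self-adjoint elements, so $h_0=\Tr_{E/F}h_E$ for a form $h_E$ of rank $1$. Thus $(h_0,h^g)=\Tr_{E/F}(h_E,ah_E)$, and this pair has class $[Q,Z]$ in $\ms M$.

Let $P_1$ be obtained from $P$ by replacing its constant term by $\nu$, and put $Q_1=P_1\bar P_1$. Then $Q_1$ is close to $Q_0$, and $Q_1(0)=\nu\bar\nu=Q(0)$. By Proposition \ref{P:rigid},
$$[Q,Z]=[Q_1,Z].$$

We claim that $[Q_1,Z]$ is represented by a pair $(h_2,h_2^b)$ with $\Nrd b=\nu$. Let $L$ run over the fields defined by the irreducible factors of $P_1$ over $K$, with multiplicity. They are good. In the orthogonal case $[Q_1,Z]=\sum[L,Z^2]$, and by Theorem \ref{T:norm} there is $b_L\in A\otimes_FL$ of reduced norm $Z$. In the unitary case $[Q_1,Z]=\sum[L,Z]$, and there is $b_L$ of reduced norm $(Z,1)\in L\times L=K\otimes_FL$. Here the first factor corresponds to the given inclusion $K\subset L$. In both cases the sum of the transfers of the pairs $(\langle1\rangle,\langle1\rangle^{b_L})$ is as claimed.

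It follows that
$$\gamma=(h_0,h^g)-(h_2,h_2^b)\in\ms K(F).$$
Clearly $w(\gamma)=[h]$. Add $(h_2,h_2^{b^{-1}})$ to both terms. Since $\operatorname{diag}(g,b^{-1})$ and $\operatorname{diag}(b,b^{-1})$ have reduced norm $1$, we find $\inv\gamma=\inv(h_0,h)=0$. By the definition of $\ms K(F)$, we have $[h]=w(\eta)$ for some $\eta\in\ms J(F)$ with $\inv\eta=0$. Proposition \ref{P:top} gives $[h]=0$.
\end{proof}

\subsection{Determinants and spinor norms}

We use two results of Merkurjev \cite[\S6]{Me1}. If $\sigma$ is unitary and $h$ is a non-zero form, then
$$\Nrd\bigl(\operatorname U(h)(F)\bigr)=\{z/\bar z:z\in\Nrd(A^*)\}.$$
If $\sigma$ is orthogonal and $h$ has rank at least $5$, then its group of spinor norms is generated by $F^{*2}$ and the norms from finite extensions which split $A$ and make $h$ isotropic. (For split $A$ this is Knebusch's norm principle.)

\begin{prop}\label{P:det}
Let $\sigma$ be unitary. If $\mu\in K^*$ is locally the reduced norm of an isometry of $h$, then it is so over $F$.
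\end{prop}
\begin{proof}
By Merkurjev's formula we may take $h=h_0$. Write $\mu=z/\bar z$. We must show that $z\in F^*\Nrd(A^*)$. Define polynomials $\varphi,\psi$ on the $F$-vector space $\operatorname{End}(M)$ by
$$\Nrd(p)=z\bigl(\psi(p)+\sqrt d\,\varphi(p)\bigr).$$
The isometries $u$ of reduced norm $\mu$ form a locally trivial $\SU(h_0)$-torsor $X$. For $u\in X$ and a scalar $c$ fixed by the involution, put
$$p(c,u)=(c+\sqrt d)+(c-\sqrt d)u.$$
Then $p(c,u)=u\,p(c,u)^*$, so $\varphi(p(c,u))=0$.

Choose regular semisimple points $u_y\in X(F_y)$, and integers $c_y$ such that $p_y=p(c_y,u_y)$ is invertible. Take $t$ so divisible that $d$ and $z$ are units, and $\operatorname{End}(M)$ is Azumaya, away from its zeros. Proposition \ref{P:approx}(1) gives $u_v\in X(F_v)$ which is integral over $R_v[1/t]$ and matches the $u_y$ to high order. In particular, $u_v$ has distinct eigenvalues outside a finite set of points of $\spec R_v[1/t]$. By the Chinese remainder theorem, there is $c_v\in R_v$ matching the $c_y$ to high order such that $p_v=p(c_v,u_v)$ is invertible on this finite set.

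At a zero of $\psi(p_v)$ on $\spec R_v[1/t]$, the kernel of $p_v$ is then an eigenspace of $u_v$ of reduced dimension $1$, on each component of the center. So such a zero is split. Lemma \ref{L:runge} now gives $p$ with $\Nrd p=z\,\psi(p)\,\nu$, where $\nu\in K$ is close to $1$. After a small perturbation, $p$ is invertible.

Multiply the constant term of $P$ by $\nu$ to get $P_1$. By Lemma \ref{L:krasner}, $P_1\bar P_1$ is good. So $\nu\Nrd\theta$ is a product of norms to $K$ from fields over which $A$ is locally split. By Theorem \ref{T:norm} it is a reduced norm, and hence so is $\nu$.
\end{proof}

\begin{prop}\label{P:spinor}
Let $\sigma$ be orthogonal and let $h$ have rank at least $5$. If $\lambda\in F^*$ is locally a spinor norm of $h$, then it is so over $F$.
\end{prop}
\begin{proof}
Over the function field of a $p$-adic curve, for every $p$, quadratic forms of dimension greater than $8$ are isotropic \cite{Le}, and algebras of period $2$ have index at most $4$ \cite{Sa,PS1}. Both facts also hold at the archimedean places. The first shows that every element of $F_v^*$ is a spinor norm for every quadratic form of dimension at least $5$. The spin group of an Albert form is $\SL_1$ of a biquaternion algebra, and $f$ is a spinor norm of that form exactly when $f^2$ is a reduced norm. So every square in $F_v^*$ is a reduced norm from $A$. By Merkurjev's description $\lambda$ is locally a reduced norm, and by Theorem \ref{T:norm} it is a product of norms from splitting fields $L$.

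Over such an $L$, let $q$ be a $5$-dimensional subform of the quadratic form $h_L$. The group $\Spin(q)$ has type $C_2$, so it satisfies the Hasse principle by Proposition \ref{P:sp}. Every element of $L^*$ is locally a spinor norm of $q$. It is therefore a spinor norm of $q$, and so of $h_L$. By Merkurjev's description, its norm to $F$ is a spinor norm of $h$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of the Theorem]
By twisting, it suffices to show that a locally trivial $G$-torsor $\ms T$ is trivial. By Shapiro's lemma we may assume that $G$ is absolutely almost simple. The groups $\SL_1(A)$ are covered by Theorem \ref{T:norm}, and the symplectic groups by Proposition \ref{P:sp}. There remain $\SU(h)$, and $\Spin(h)$ with $h$ of rank at least $5$.

Let $h'$ be the form associated to $\ms T$. Embed $G$ in the corresponding group of the hyperbolic form $h\perp-h\perp H$, where $H$ is hyperbolic of large rank. By Theorem \ref{T:stable}, $h'\perp-h\perp H$ is hyperbolic. So $h'\cong h$ by Witt cancellation.

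In the unitary case, $\ms T$ is then the torsor of isometries of $h$ with a given reduced norm, and it is trivial by Proposition \ref{P:det}.

In the orthogonal case, the kernel of $\H^1(F,\SO(h))\to\H^1(F,\operatorname O(h))$ has a non-trivial element only when $\alpha\ne0$. That element has obstruction $\alpha$, so it does not lift to $\Spin(h)$ \cite[\S2]{BP1}. Thus $\ms T$ comes from a class $\lambda\in\H^1(F,\mu_2)=F^*/F^{*2}$. It is trivial over a field exactly when $\lambda$ is a spinor norm there. Proposition \ref{P:spinor} completes the proof.
\end{proof}

\end{document}
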